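\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{Regularity of flat free boundaries in higher order and vectorial Bernoulli problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bernoulli free boundary problem for an arbitrary positive definite quadratic form in the $m$-th derivatives of a vector valued function, in any dimension. We prove that if an almost minimiser is close in $L^2$ to a half-space solution, then its free boundary is a $C^{1,\alpha}$ graph. The theorem covers linear elasticity and the biharmonic Alt--Caffarelli problem, for which it was known in the plane. The proof is by linearisation and uses no maximum principle or monotonicity formula.

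For the biharmonic problem we show in addition that every free boundary point with an exterior ball is regular. As a consequence, in every dimension, the boundary of a clamped plate of least buckling load is $C^\infty$ on a dense open subset.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\OO\subset\R^n$, $n\ge2$, be an open set. In the biharmonic Alt--Caffarelli problem one minimises
\begin{equation}\label{bih}
\int_\OO(\Delta u)^2dx+|\{u\neq0\}|
\end{equation}
over the functions $u\in W^{2,2}(\OO)$ with prescribed boundary values. We write $\Omega_u:=\{u\ne0\}$ and call $\Gamma_u:=\partial\Omega_u\cap\OO$ the free boundary. Wherever $\Gamma_u$ is a smooth hypersurface with $\Omega_u$ on one side only, a minimiser satisfies
\[
\Delta^2u=0\ \text{ in }\Omega_u,\qquad u=|\nabla u|=0,\quad|\Delta u|=1\ \text{ on }\Gamma_u .
\]
This is the local model for the problem of P\'olya and Szeg\H{o} \cite{PS}, who asked which clamped plate of given volume has the least buckling load. Optimal shapes exist \cite{AB,St}, but the known arguments that identify them with balls presuppose a smooth boundary, see \cite{SW}.

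For the Dirichlet energy, Alt and Caffarelli \cite{AC} proved that flat free boundaries are $C^{1,\alpha}$. See \cite{DS} for another proof, \cite{DET} for almost minimisers, and \cite{CSY,KL,MTV} for vector valued harmonic functions. These works depend on the maximum principle. Dipierro, Karakhanyan and Valdinoci \cite{DKV} found a monotonicity formula for a variant of \eqref{bih} in dimension $n=2$. Lamboley and Nahon \cite{LN} combined it with an epiperimetric inequality and proved, again for $n=2$, that the free boundary of \eqref{bih} is analytic near flat points. More recently De Philippis, Hirsch and Nahon \cite{DHN} obtained the optimal regularity of minimisers for higher order and vectorial Bernoulli problems, as a first step towards the regularity of their free boundaries. To our knowledge, the smoothness of flat free boundaries has remained open for \eqref{bih} when $n\ge3$, and for coupled systems such as that of elasticity.

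We settle this question for all functionals of the form
\begin{equation}\label{J}
J[u,B]:=\int_BQ(D^mu)\,dx+|\Omega_u\cap B|,\qquad u:\OO\to\R^N,
\end{equation}
where $m,N\ge1$ and $Q$ is a positive definite quadratic form. Adding a null Lagrangian to $Q$ does not change the minimisers. Hence \eqref{J} includes \eqref{bih}, with $Q=|D^2u|^2$, and its polyharmonic analogues. It also includes anisotropic linear elasticity, whose energy density becomes positive definite after adding a small multiple of $(\operatorname{div}u)^2-\operatorname{tr}(Du\,Du)$.

Our starting point is the method that Aleksanyan \cite{Al}, following Andersson \cite{An}, used for the biharmonic obstacle problem. There the flatness of a solution is measured by an integral norm of its tangential derivatives. After division by this norm, the tangential derivatives converge strongly to solutions of a linear problem in a half-ball, and a rotation of the coordinates removes the leading term of the limit. In \cite{Al} the strong convergence comes from the convexity of the problem, which allows one to average a solution with its translates. The functional \eqref{J} is not convex. Averaging two functions of flatness $\eps$ costs a volume of order $\eps$, whereas the available energy is of order $\eps^2$. Our main task is to build competitors that avoid this loss.

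Section 2 contains the basic estimates for almost minimisers of \eqref{J}. They are of a standard kind, and we prove them in the form needed later.

In Section 3 we write a flat almost minimiser as a one-dimensional solution, bent along a Lipschitz graph, plus a remainder. The support of the bent solution differs from $\Omega_u$ by a set of measure $O(\eps^2)$. We can then modify the remainder and the graph in two different annuli, and the linearisation goes through. The main result is Theorem \ref{main}: if $u$ is close in $L^2(B_1)$ to a half-space solution $\xi(x\cdot e)_+^m/m!$, then $\Omega_u$ is locally the region above a $C^{1,\alpha}$ graph. It follows that the free boundary is regular near every point where $\Omega_u$ has a measure theoretic normal (Corollary \ref{reduced}). Two devices in this section are borrowed. The Lipschitz truncation of a $BV$ height function comes from the theory of minimal surfaces, see \cite{DLS}, and the choice of a good sphere by means of a limit measure comes from \cite{EG}.

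In Section 4 we show that $u$ is $C^{m,\alpha}$ up to a flat free boundary, and then return to \eqref{bih}. For this functional we prove that the regular points are dense in $\partial\overline{\Omega_u}\cap\OO$ and form a $C^\infty$ hypersurface (Theorem \ref{plate}). The same holds for the optimal plates of P\'olya and Szeg\H{o} (Corollary \ref{buckling}).

We do not estimate the size of the singular set, and we prove density of the regular points and $C^\infty$-regularity only in the biharmonic case. The divergence constraint of the Stokes problem considered in \cite{DHN} is not covered.

\section{The Bernoulli problem of order $m$}

We fix $\Lambda\ge1$ and assume that
\[
\Lambda^{-1}|A|^2\le Q(A)\le\Lambda|A|^2
\]
for all symmetric $m$-tensors $A$ with values in $\R^N$. The bilinear form associated with $Q$ is denoted by $\langle\cdot,\cdot\rangle$. Unless we say otherwise, constants depend only on $n,m,N,\Lambda$. A rotation changes $Q$ but preserves these bounds. For this reason $Q=Q_j$ may vary in our compactness arguments, and we always pass to a subsequence with $Q_j\to Q$.

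We write $x=(x',x_n)$, $\C_r:=\{|x'|<r,\ |x_n|<r\}$ and $S^+:=S\cap\{x_n>0\}$ for any set $S$. The characteristic function of $\{x_n>0\}$ is $\chi_+$. We often use that the derivatives of $u\in W^{m,2}$ up to order $m$ vanish a.e.\ outside $\Omega_u$.

\subsection{Almost minimisers and nondegeneracy}

\begin{definition}
Let $\delta\ge0$. A function $u\in W^{m,2}_{loc}(\OO;\R^N)$ is a $\delta$-minimiser in $\OO$ if
\[
J[u,B]\le(1+\delta)J[v,B]
\]
for all balls $B\subset\subset\OO$ and all $v\in u+W_0^{m,2}(B;\R^N)$. A $0$-minimiser is called a minimiser. For $\kappa\ge0$ and $0<\alpha<1$, we call $u$ a $(\kappa,\alpha)$-minimiser if it is a $\kappa r^{2\alpha}$-minimiser in every ball $B_r(x)\subset\OO$.
\end{definition}

The rescaling
\[
u_{r,x_0}(x):=r^{-m}u(x_0+rx),\qquad u_r:=u_{r,0},
\]
preserves $\delta$-minimisers and turns $(\kappa,\alpha)$-minimisers into $(\kappa r^{2\alpha},\alpha)$-minimisers.

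\begin{lemma}\label{nondeg}
Let $u$ be a $1$-minimiser in $B_1$. Then
\begin{equation}\label{cacc}
J[u,B_{1/2}]\le C\int_{B_1}|u|^2 .
\end{equation}
Moreover, there is $c_0>0$ such that $\int_{B_1}|u|^2\le c_0$ implies $u=0$ a.e.\ in $B_{1/4}$.
\end{lemma}

\begin{proof}
Let $\frac12\le s<t\le\frac34$, and let $\zeta\in C_0^\infty(B_t)$ be a standard cut-off function with $\zeta=1$ in $B_s$. The competitor $(1-\zeta)u$ vanishes in $B_s$ and outside $\Omega_u$. Hence
\[
J[u,B_s]\le C_1J[u,B_t\setminus B_s]+C\sum_{k<m}(t-s)^{2k-2m}\int_{B_t}|D^ku|^2 .
\]
Add $C_1J[u,B_s]$ to both sides, and use the interpolation inequality
\[
\int_{B_t}|D^ku|^2\le l^{2m-2k}\int_{B_t}|D^mu|^2+Cl^{-2k}\int_{B_t}|u|^2
\]
with $l$ a small multiple of $t-s$. We obtain
\[
J[u,B_s]\le\vartheta J[u,B_t]+C(t-s)^{-2m}\int_{B_1}|u|^2
\]
with $\vartheta<1$, and \eqref{cacc} follows from \cite[Lemma 6.1]{Gi}.

Put $a(x,r):=r^{-n}J[u,B_r(x)]$. If $a(x,r)\le|B_1|/2$, then $u$ and its derivatives vanish on half of $B_r(x)$. The Sobolev and Poincar\'e inequalities then give
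\[
\int_{B_r(x)}|u|^2\le C|\Omega_u\cap B_r(x)|^{2/n}r^{2m-2}\int_{B_r(x)}|D^mu|^2 .
\]
By the rescaled form of \eqref{cacc}, $a(x,r/2)\le Ca(x,r)^{1+2/n}$. If $c_0$ is small, then $a(x,1/4)$ is small for every $x\in B_{1/4}$, and so $a(x,r)\to0$ as $r\to0$. Thus $\Omega_u$ has no density point in $B_{1/4}$.
\end{proof}

\subsection{Continuity and compactness}

\begin{lemma}\label{cont}
There is $\delta_0\in(0,1]$ such that every $\delta_0$-minimiser in $B_1$ satisfies
\[
\|u\|_{C^{m-1,1/2}(B_{1/4})}\le C\big(1+\|u\|_{L^2(B_1)}\big).
\]
If $u$ is a $(\kappa,\alpha)$-minimiser in $\OO$, then $D^mu\in BMO_{loc}(\OO)$.
\end{lemma}

\begin{proof}
Let $u$ be a $\delta$-minimiser near the closure of $B_r=B_r(x)$, and let $v$ minimise $\int_{B_r}Q(D^mv)$ in $u+W^{m,2}_0(B_r)$. Then
\[
\int_{B_r}Q(D^m(u-v))=\int_{B_r}\big(Q(D^mu)-Q(D^mv)\big)\le\delta\int_{B_r}\big(Q(D^mu)+1\big)+|B_r\setminus\Omega_u| .
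\]
Set
\[
\phi(r)^2:=\fint_{B_r}|D^mu|^2,\qquad\psi(r)^2:=\fint_{B_r}\Big|D^mu-\fint_{B_r}D^mu\Big|^2 .
\]
The function $v$ solves an elliptic system with constant coefficients. Its interior estimates give, for $0<\theta<1/2$,
\begin{equation}\label{camp}
\phi(\theta r)\le C\phi(r)+C\theta^{-n/2}\eta(r),\qquad
\psi(\theta r)\le C\theta\psi(r)+C\theta^{-n/2}\eta(r),
\end{equation}
where
\[
\eta(r):=\sqrt\delta\,(1+\phi(r))+\big(|B_r\setminus\Omega_u|/|B_r|\big)^{1/2}.
\]
Given $\beta>0$, choose first $\theta$ and then $\delta$ small. The first inequality becomes $\phi(\theta r)\le\frac12\theta^{-\beta}\phi(r)+C_\beta$, so that $\phi(r)=O(r^{-\beta})$. With $\beta=1/2$, Morrey's lemma and \eqref{cacc} prove the first statement. For a $(\kappa,\alpha)$-minimiser we take $\beta=\alpha$ and work in small balls. Then $\eta(r)$ is bounded, and the second inequality in \eqref{camp} shows that $\psi(r)$ is bounded, locally uniformly in $x$.
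\end{proof}

We shall always use the continuous representative, so that $\Omega_u$ is open. For a sequence $u_j$ we write $\Omega_j:=\Omega_{u_j}$.

\begin{lemma}\label{compact}
Let $u_j$ be $\delta_j$-minimisers in $\OO$, bounded in $L^2_{loc}(\OO)$, and let $\delta_j\to0$. Along a subsequence, $u_j$ converges to a minimiser $u$ in $W^{m,2}_{loc}\cap C^{m-1}_{loc}$, and $\chi_{\Omega_j}\to\chi_{\Omega_u}$ in $L^1_{loc}$. For large $j$, the set $\Omega_j$ contains any given compact subset of $\Omega_u$, and it misses any given compact subset of $\OO\setminus\overline{\Omega_u}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{nondeg} and \ref{cont} we may assume that $u_j\to u$ in $C^{m-1}_{loc}$ and weakly in $W^{m,2}_{loc}$, and that $|D^mu_j|^2dx$ converges weakly to a measure $\mu$. The last assertion follows from the uniform convergence and Lemma \ref{nondeg}.

Take a ball $B_r\subset\subset\OO$ with $\mu(\partial B_r)=0$, and $v\in u+W_0^{m,2}(B_r)$. Let $\zeta\in C_0^\infty(B_{r+\tau})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $B_r$. Comparing $u_j$ with $\zeta v+(1-\zeta)u_j$, we get
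\[
\limsup_{j\to\infty}J[u_j,B_r]\le J[v,B_r]+C\mu(A)+C\int_A(1+|D^mu|^2),\qquad A:=\overline{B}_{r+\tau}\setminus B_r .
\]
The error terms vanish as $\tau\to0$. Both terms of $J$ are lower semicontinuous, so $u$ is a minimiser. The choice $v=u$ shows that both terms converge. Since $\chi_{\Omega_u}\le\liminf\chi_{\Omega_j}$, this gives the strong convergence of $D^mu_j$ and of $\chi_{\Omega_j}$.
\end{proof}

\section{Regularity of the free boundary}

We now study almost minimisers that are close to a solution depending on one variable only.

\subsection{One-dimensional solutions}

Let $\mathscr H$ be the set of pairs $p=(\xi,e)\in\R^N\times\R^n$ with $|e|=1$ and $Q(\xi\otimes e^{\otimes m})=1$. For $p\in\mathscr H$ put
\[
P_p:=\xi\otimes e^{\otimes m},\qquad h_p(x):=\frac{\xi}{m!}(x\cdot e)_+^m .
\]
The map $p\mapsto P_p$ is an immersion, so it is bi-Lipschitz on subsets of $\mathscr H$ of small diameter. We define the excess
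\[
E_p(u,B):=\int_{B\cap\Omega_u}Q(D^mu-P_p)\,dx .
\]
The tensor $P_p$ has no tangential components. Hence the excess controls the highest derivatives of the tangential gradient of $u$, which is the quantity used in \cite{Al}.

\begin{example}\label{calib}
If $u-v\in W_0^{m,2}(B)$, then
\begin{equation}\label{null}
E_p(u,B)-E_p(v,B)=J[u,B]-J[v,B].
\end{equation}
In particular $h_p$ is a minimiser in $\R^n$.
\end{example}

\begin{proof}
This is the usual calibration argument. Since $Q(P_p)=1$, we have $E_p(u,B)=J[u,B]-2\int_B\langle P_p,D^mu\rangle$, and the last integral depends only on the boundary values of $u$. Finally $E_p(h_p,B)=0$.
\end{proof}

Next we bend $h_p$ along a Lipschitz graph. Take $e=e_n$ and write $P=\xi\otimes e_n^{\otimes m}$. For $G\in C^\infty(\C^+_{5/4})$ let
\[
Z(G):=\sum_{k=1}^my_n^{k-1}|D^kG|,\qquad\ell(G):=-\frac{y_n^{m-1}}{(m-1)!}\,G\,\xi .
\]
We call $G$ admissible if $|G|\le1/8$ and $Z(G)\le1/2$. In that case $G$ is Lipschitz up to $\{y_n=0\}$. The map $\Psi_G(y):=y+G(y)e_n$ is bi-Lipschitz, and its image contains
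\[
\Omega_G:=\{x\in\C_1:\ x_n>G(x',0)\}.
\]
We define $h_G$ in $\C_1$ by $h_G(\Psi_G(y))=\xi y_n^m/m!$ on $\Omega_G$, and by $h_G=0$ elsewhere.

\begin{lemma}\label{bent}
If $G$ is admissible, then $h_G\in W^{m,\infty}(\C_1)$ and
\begin{equation}\label{taylor}
\big|(D^mh_G)\circ\Psi_G-P-D^m\ell(G)\big|\le C|\xi|Z(G)^2,\qquad|D^m\ell(G)|\le C|\xi|Z(G).
\end{equation}
This holds for any $\xi\in\R^N$.
\end{lemma}

\begin{proof}
In the variables $y$ we have $\partial_{x_i}=\partial_{y_i}-(1+G_{y_n})^{-1}G_{y_i}\partial_{y_n}$ for $1\le i\le n$. Let $z:=(y_n^{k-1}D^kG)_{k=1}^m$. By induction on $i\le m$,
\[
(D^ih_G)\circ\Psi_G=y_n^{m-i}\,\Pi_i(z),
\]
where $\Pi_i$ is a polynomial in $(1+G_{y_n})^{-1}$ and the first $i$ entries of $z$. Its coefficients are linear in $\xi$ and independent of $G$. Thus the derivatives of order less than $m$ vanish on the graph, and $h_G\in W^{m,\infty}$.

To identify the linear part of $\Pi_m$, replace $G$ by $sG$. Since $\Psi_{sG}^{-1}(x)=x-sG(x)e_n+O(s^2)$, we have $h_{sG}=\xi x_n^m/m!+s\ell(G)+O(s^2)$, together with all derivatives, locally in $\{x_n>0\}$. Therefore $\Pi_m(0)=P$ and $D\Pi_m(0)z=D^m\ell(G)$. Now \eqref{taylor} is Taylor's formula for $\Pi_m$.
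\end{proof}

For a subspace $Y\subset\R^N$, let $\mathscr X_Y$ be the space of $w\in W^{m,2}(B_r^+;\R^N)$ such that, on $\{x_n=0\}$,
\[
\partial_n^kw=0\ \text{ for }0\le k\le m-2,\qquad\partial_n^{m-1}w\in Y .
\]
We shall meet the linear problem
\begin{equation}\label{linear}
w\in\mathscr X_Y,\qquad\int_{B_r^+}\langle D^mw,D^m\varphi\rangle=0\quad\text{for all }\varphi\in\mathscr X_Y\text{ vanishing near }\partial B_r .
\end{equation}
The regularity of its solutions is recalled in Appendix A.

\begin{lemma}\label{liouville}
Let $u$ be a minimiser in $\R^n$ with $\sup_{R\ge1}\fint_{B_R}|D^mu|^2<\infty$. If $\Omega_u=\{x_n>0\}$ up to a null set, then $u=h_p$ for some $p=(\xi,e_n)\in\mathscr H$.
\end{lemma}

\begin{proof}
Variations supported in $\{x_n>0\}$ do not increase the volume. Hence $u$ solves \eqref{linear} with $Y=\{0\}$ in every half-ball. Lemma \ref{app} applied to $u_R$ gives $|D^{m+1}u|\le C/R$ in $B^+_{R/2}$. So $u=\xi(x_n)_+^m/m!$ for some $\xi\ne0$.

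Let $G\in C_0^\infty(B_{1/2})$. By \eqref{taylor} and a change of variables,
\begin{align*}
\frac{d}{ds}\Big|_{s=0}J[h_{sG},B_1]&=\int_{\{y_n>0\}}\Big(2\langle P,D^m\ell(G)\rangle+(Q(P)+1)G_{y_n}\Big)dy\\
&=(Q(P)-1)\int G(y',0)\,dy' .
\end{align*}
This derivative is zero, so $Q(P)=1$.
\end{proof}

\subsection{The class $\mathscr B_p(\eps,\delta)$ of flat almost minimisers}

\begin{definition}\label{class}
Let $p=(\xi,e)\in\mathscr H$, $\eps>0$ and $0\le\delta\le\delta_0$. We write $u\in\mathscr B_p(\eps,\delta)$ if
\begin{enumerate}
\item $u$ is a $\delta$-minimiser in $B_4$ and $0\in\Gamma_u$;
\item $E_p(u,B_4)\le\eps^2$;
\item $u=0$ in $B_4\cap\{x\cdot e<-1\}$.
\end{enumerate}
\end{definition}

No regularity of $\Omega_u$ is assumed. The third condition is needed because the polynomial $\xi(x\cdot e)^m/m!$ also has zero excess.

\begin{lemma}\label{close}
Let $\sigma>0$. If $\eps$ and $\delta$ are small enough, depending on $\sigma$, then every $u\in\mathscr B_p(\eps,\delta)$ satisfies $\|u-h_p\|_{C^{m-1}(B_3)}\le\sigma$ and
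\[
B_3\cap\{x\cdot e>\sigma\}\ \subset\ B_3\cap\Omega_u\ \subset\ \{x\cdot e\ge-\sigma\}.
\]
\end{lemma}

\begin{proof}
Take $u_j\in\mathscr B_{p_j}(\eps_j,\delta_j)$ with $\eps_j,\delta_j\to0$ and $p_j=(\xi_j,e_n)\to p$. By the Poincar\'e inequality, $u_j$ is bounded in $W^{m,2}(B_4)$. In view of Lemma \ref{compact}, it is enough to show that any limit $u$ equals $h_p$.

We have $D^mu=P_p\chi_{\Omega_u}$, and $u=0$ for $x_n<-1$. Hence $u=\xi f(x_n)$, where $f=0$ on $(-4,-1)$ and $f^{(m)}=\chi_{\{f\ne0\}}$. The function $f$ is nonnegative and nondecreasing, so $f=(x_n-a)_+^m/m!$ for some $a$. If $a\ne0$, the last assertion of Lemma \ref{compact} contradicts $0\in\Gamma_{u_j}$.
\end{proof}

\subsection{Approximation by Lipschitz graphs}

The essential point in the next lemma is that the error in volume is quadratic in $\eps$.

\begin{lemma}\label{lip}
Let $p=(\xi,e_n)$, let $\sigma$ and $\eps$ be small, and let $u\in\mathscr B_p(\eps,\delta)$ satisfy the conclusion of Lemma \ref{close}. Then there is an admissible $G$ such that $Z(G)\le1/4$,
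\begin{equation}\label{Gbounds}
y_n^k|D^kG|\le C_k\sigma\quad(k\ge0),\qquad\|y_n^{k-1}D^kG\|_{L^2(\C^+_{5/4})}\le C_k\eps\quad(k\ge1),
\end{equation}
and
\begin{equation}\label{approx}
|(\Omega_u\cap\C_1)\,\triangle\,\Omega_G|\le C\eps^2,\qquad\|u-h_G\|_{W^{m,2}(\C_1)}\le C\eps .
\end{equation}
\end{lemma}

\begin{proof}
In $\C_2$ consider
\[
U:=|\xi|^{-2}\,\xi\cdot\partial_n^{m-1}u,\qquad F:=\nabla U-e_n\chi_{\Omega_u}.
\]
The function $U$ is continuous, $|U-(x_n)_+|\le C\sigma$, and $U=0$ for $x_n<-\sigma$. Both $U$ and $F$ vanish a.e.\ outside $\Omega_u$, and $\int|F|^2\le C\eps^2$.

\textit{Step 1: Vertical lines.} Let $b(x')$ be the largest $x_n\in[-2,2]$ with $U(x',x_n)\le0$, and let $I(x'):=\{x_n\in(-2,b(x')):(x',x_n)\in\Omega_u\}$. For a.e.\ $x'$,
\[
0=\int_{-2}^{b(x')}\partial_nU\,dx_n=|I(x')|+\int_{I(x')}F_n\,dx_n .
\]
By the Cauchy--Schwarz inequality, $|I(x')|\le\int|F|^2dx_n$. Almost every point above the graph of $b$ belongs to $\Omega_u$, since $U>0$ there. Therefore
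\begin{equation}\label{b}
|(\Omega_u\,\triangle\,\{x_n>b(x')\})\cap\C_2|=\int|I(x')|\,dx'\le C\eps^2 .
\end{equation}

\textit{Step 2: A height function of bounded variation.} On $K:=\{|y'|<2,\ 0<y_n<3/2\}$ define
\[
f(y):=|\{x_n\in(-2,2):U(y',x_n)\le y_n\}|-2-y_n .
\]
Then $|f|\le C\sigma$, and
\begin{equation}\label{trace}
|f(y',0+)-b(y')|\le|I(y')|\quad\text{for a.e. }y'.
\end{equation}
Let $\Phi(x):=(x',U(x))$. We claim that for $\varphi\in C_0^\infty(K)$
\begin{equation}\label{push}
\int_K\varphi\,dy=\int_{\C_2}\varphi(\Phi)(1+F_n)\,dx,\qquad\int_Kf\,\nabla\varphi\,dy=\int_{\C_2}\varphi(\Phi)F\,dx .
\end{equation}
Where $\varphi(\Phi)\ne0$ we have $\nabla U=e_n+F$ a.e. On each vertical line $U$ runs from $0$ to a value above $3/2$, and this gives the first identity. For the second, put $\Theta(y',s):=\int_s^\infty\varphi(y',t)\,dt$. By Fubini's theorem,
\[
\int_K(f+2+y_n)\,\partial_i\varphi\,dy=
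\begin{cases}
\int(\partial_i\Theta)(\Phi)\,dx=\int\varphi(\Phi)\,\partial_iU\,dx,&i<n,\\[2pt]
-\int\varphi(\Phi)\,dx,&i=n.
\end{cases}
\]
In the case $i<n$ we used that $\partial_i[\Theta(\Phi)]$ has integral zero. Together with the first identity, this proves \eqref{push}.

Fix a small constant $\lambda\in(0,1/2]$, to be chosen in Step 4. Let $\mu_0$, $\mu_1$ and $\nu$ be the restrictions to $K$ of the images under $\Phi$ of the measures
\[
\chi_{\{|F|\le\lambda\}}dx,\qquad|F|\chi_{\{|F|\le\lambda\}}dx,\qquad|F|\chi_{\{|F|>\lambda\}}dx .
\]
Then $\nu(K)\le C\eps^2$. Also $\mu_1=a\mu_0$, where $0\le a\le\lambda$ and, by Jensen's inequality, $\int a^2d\mu_0\le C\eps^2$. The first identity in \eqref{push} gives $\mu_0\le2(dy+\nu)$, so $\mu_0=2\vartheta(dy+\nu)$ for a Borel function $0\le\vartheta\le1$. The second gives $|Df|\le\mu_1+\nu$. With $\tilde a:=2a\vartheta$ we conclude that
\begin{equation}\label{Df}
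|Df|\le\tilde a\,dy+2\nu,\qquad0\le\tilde a\le2\lambda,\qquad\int_K\tilde a^2dy\le C\eps^2 .
\end{equation}

\textit{Step 3: Truncation.} Let $K_0$ be the set of Lebesgue points $y\in K$ of $f$ such that $\nu(B_r(y))\le\lambda|B_r|$ for all $r>0$. By the maximal inequality, $|K\setminus K_0|\le C\eps^2$. On $K_0$ the maximal function of $|Df|$ is at most $4\lambda$. Since $K$ is a fixed convex domain, $f|_{K_0}$ is Lipschitz with constant $C_n\lambda$, cf.\ \cite[Theorem 5.34]{AFP}. Extend it to a function $\tilde f$ on $\overline K$ with the same Lipschitz constant and with $|\tilde f|\le C\sigma$.

Almost everywhere on $K_0$, the gradient $\nabla\tilde f$ equals the density of $Df$, and the density of $\nu$ is at most $\lambda$. Hence \eqref{Df} implies
\[
\int_K|\nabla\tilde f|^2\le C\eps^2,\qquad|D(f-\tilde f)|(K)\le2\nu(K)+C|K\setminus K_0|\le C\eps^2 .
\]
The function $f-\tilde f$ vanishes on more than half of $K$. By the Poincar\'e and trace inequalities in $BV$, together with \eqref{b} and \eqref{trace},
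\begin{equation}\label{ftrace}
\int|\tilde f(y',0)-b(y')|\,dy'\le C\eps^2 .
\end{equation}

\textit{Step 4: Regularisation.} Take a mollifier $\omega$ supported in $B_{1/10}$ and set
\[
G(y):=\int\tilde f(y+y_nz)\,\omega(z)\,dz,\qquad y\in\C^+_{5/4}.
\]
Then $G(y',0)=\tilde f(y',0)$. Letting all derivatives, or all but one, fall on the kernel, we find
\[
y_n^k|D^kG(y)|\le C_k\sup|\tilde f|\quad(k\ge0),\qquad y_n^{k-1}|D^kG(y)|\le C_k\fint_{B_{y_n/10}(y)}|\nabla\tilde f|\quad(k\ge1).
\]
We choose $\lambda$ so small that $Z(G)\le1/4$. The maximal theorem gives \eqref{Gbounds}. The first estimate in \eqref{approx} follows from \eqref{b} and \eqref{ftrace}. Finally,
\[
D^m(u-h_G)=(D^mu-P\chi_{\Omega_u})-(D^mh_G-P\chi_{\Omega_G})+P(\chi_{\Omega_u}-\chi_{\Omega_G}),
\]
and each term is bounded by $C\eps$ in $L^2(\C_1)$. For the second term we use \eqref{taylor}. Since $u-h_G=0$ for $x_n<-1/2$, the Poincar\'e inequality completes the proof.
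\end{proof}

\subsection{Linearisation}

Let $u_j\in\mathscr B_{p_j}(\eps_j,\delta_j)$, where $p_j=(\xi_j,e_n)\to(\xi,e_n)$ and
\[
\eps_j\to0,\qquad\delta_j/\eps_j^2\to0 .
\]
Write $P_j:=P_{p_j}$ and
\[
T_j:=\eps_j^{-1}(D^mu_j-P_j\chi_{\Omega_j}).
\]
The sequence $T_j$ is bounded in $L^2(B_4)$. Its components include the derivatives of order $m-1$ of the normalised tangential derivatives $\partial_iu_j/\eps_j$, $i<n$.

\begin{lemma}\label{strong}
There is a solution $w$ of \eqref{linear} in $B^+_{1/2}$, with $Y=\R\xi$ and $\|w\|_{W^{m,2}(B_{1/2}^+)}\le C$, such that along a subsequence
\[
T_j\to\chi_+D^mw\quad\text{strongly in }L^2(B_{1/2}).
\]
\end{lemma}

\begin{proof}
Lemma \ref{close} holds for $u_j$ with some $\sigma_j\to0$. Let $G_j$ be given by Lemma \ref{lip}, let $c_j$ be its mean value, and put
\[
\gamma_j:=\frac{G_j-c_j}{\eps_j},\qquad\rho_j:=\frac{u_j-h_{G_j}}{\eps_j}.
\]
All bent solutions with index $j$ are formed with the vector $\xi_j$.

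\textit{Step 1: The weak limit.} By \eqref{Gbounds}, a subsequence of $\gamma_j$ converges to a function $\gamma$ weakly in $W^{1,2}(\C_{5/4}^+)$ and smoothly on compact subsets, and $\|\gamma\|_{L^2}+\|Z(\gamma)\|_{L^2}\le C$. Moreover,
\begin{equation}\label{lower}
y_n^kD^k\gamma_j\to y_n^kD^k\gamma\quad\text{in }L^2(B_1^+)\text{ for all }k\ge0 .
\end{equation}
For $k=0$ this is Rellich's theorem. For $k\ge1$ it holds because the norms over $\{y_n<t\}$ are at most $C_kt$. By \eqref{approx}, we may also assume that $\rho_j\to\rho$ weakly in $W^{m,2}(\C_1)$ and strongly in $W^{m-1,2}(\C_1)$. The limit $\rho$ vanishes for $x_n<0$. Define
\[
w:=\rho+\ell(\gamma).
\]
On a compact subset of $\C_1^+$ and for large $j$, we have $T_j=D^m\rho_j+\eps_j^{-1}(D^mh_{G_j}-P_j)$. By \eqref{taylor} the last term converges uniformly to $D^m\ell(\gamma)$. On a compact subset of $\{x_n<0\}$ we have $T_j=0$ for large $j$. Thus
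\begin{equation}\label{weak}
T_j\rightharpoonup\chi_+D^mw\quad\text{weakly in }L^2(\C_1).
\end{equation}

For small $t>0$ let $\gamma^t(y):=\gamma(y+te_n)$, and let $\rho^t$ be the mollification of $\rho(\cdot-te_n)$ at scale $t/2$. Then $\gamma^t$ is smooth up to $\{y_n=0\}$, and $\rho^t=0$ for $x_n<t/2$. As $t\to0$,
\begin{equation}\label{dense}
\|\gamma^t-\gamma\|_{L^2(B_1^+)}+\|Z(\gamma^t-\gamma)\|_{L^2(B_1^+)}+\|\rho^t-\rho\|_{W^{m,2}(B_{7/8})}\to0 .
\end{equation}
For the middle term we used the generalised dominated convergence theorem and $Z(\gamma^t)\le Z(\gamma)(\cdot+te_n)$. It follows that $\rho^t+\ell(\gamma^t)\to w$ in $W^{m,2}(B^+_{7/8})$. Hence $w\in\mathscr X_{\R\xi}$, with norm at most $C$.

\textit{Step 2: The competitor.} By Lemma \ref{lip}, the measures
\[
\Big(|D^m\rho_j|^2+\chi_+Z(\gamma_j)^2+\eps_j^{-2}\chi_{\Omega_j\setminus\Omega_{G_j}}\Big)dx
\]
have bounded mass in $B_1$. Let $\mu$ be their weak limit along a subsequence, and fix $r\in(\frac12,\frac34)$ with $\mu(\partial B_r)=0$. For small $\tau>0$ put
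\[
B:=B_{r+4\tau},\qquad A:=\overline B_{r+5\tau}\setminus B_{r-\tau}\subset B_{7/8}\setminus B_{1/2}.
\]
Choose cut-off functions $\zeta_1\in C_0^\infty(B_{r+2\tau})$ and $\zeta_2\in C_0^\infty(B)$, with values in $[0,1]$, such that $\zeta_1=1$ in $B_{r+\tau}$ and $\zeta_2=1$ in $B_{r+3\tau}$.

Let $g\in C_0^\infty(B_{1/2})$ and $\varphi\in C_0^\infty(B_{1/2}^+;\R^N)$ be arbitrary. Put $\bar\gamma:=\gamma^t+g$ and $\bar\rho:=\rho^t+\varphi$, and define
\[
\tilde G_j:=c_j+\eps_j\big((1-\zeta_1)\gamma_j+\zeta_1\bar\gamma\big),\qquad
v_j:=h_{\tilde G_j}+\eps_j\big((1-\zeta_2)\rho_j+\zeta_2\bar\rho\big).
\]
Note that the graph is moved only where the old remainder $\rho_j$ has been removed completely. By the Leibniz rule,
\begin{equation}\label{leib}
\eps_j^{-1}Z(\tilde G_j)\le(1-\zeta_1)Z(\gamma_j)+\zeta_1Z(\bar\gamma)+C_\tau\chi_A\sum_{k<m}y_n^k|D^k(\gamma_j-\bar\gamma)| .
\end{equation}
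This and \eqref{Gbounds} show that $\tilde G_j$ is admissible for large $j$ and tends to zero uniformly.

From now on $j$ is large. The maps $\Psi_{G_j}$ and $\Psi_{\tilde G_j}$ move points by less than $\tau$, and they agree outside $B_{r+2\tau}$. Hence $h_{\tilde G_j}=h_{G_j}$ and $\Omega_{\tilde G_j}=\Omega_{G_j}$ outside $B_{r+3\tau}$. In particular $v_j-u_j$ has compact support in $B$. The function $\bar\rho$ is supported at a positive distance above $\{x_n=0\}$, and $\rho_j$ vanishes outside $\Omega_j\cup\Omega_{G_j}$. Therefore, in $B$,
\[
\Omega_{v_j}\subset S_j:=\Omega_{\tilde G_j}\cup(\Omega_j\setminus B_{r+3\tau}),\qquad
S_j\setminus\Omega_{\tilde G_j}\subset A\cap(\Omega_j\setminus\Omega_{G_j}).
\]
Since $Q_j\ge0$, we obtain
\[
\eps_j^{-2}E_{p_j}(v_j,B)\le\int_BQ_j(V_j),\qquad V_j:=\eps_j^{-1}(D^mv_j-P_j\chi_{S_j}),
\]
and we split $V_j$ as
\[
V_j=\frac{D^mh_{\tilde G_j}-P_j\chi_{\Omega_{\tilde G_j}}}{\eps_j}+D^m\big((1-\zeta_2)\rho_j+\zeta_2\bar\rho\big)-\frac{P_j}{\eps_j}\chi_{S_j\setminus\Omega_{\tilde G_j}} .
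\]

In $B_r$ we have $v_j=h_{c_j+\eps_j\bar\gamma}+\eps_j\bar\rho$. By \eqref{taylor}, $V_j$ is uniformly bounded there and converges a.e.\ to $\chi_+D^m(\bar\rho+\ell(\bar\gamma))$. In $B\setminus B_r$ we estimate the three terms of $V_j$ separately. Using \eqref{taylor}, \eqref{leib}, \eqref{lower} and the strong convergence of $\rho_j$ in $W^{m-1,2}$, we get
\begin{align*}
\limsup_{j\to\infty}\int_{B\setminus B_r}|V_j|^2&\le C\mu(A)+C\int_{A^+}\big(Z(\gamma^t)^2+|D^m\rho^t|^2\big)\\
&\quad+C_\tau\Big(\sum_{k<m}\|y_n^kD^k(\gamma-\gamma^t)\|^2_{L^2(A^+)}+\|\rho-\rho^t\|^2_{W^{m-1,2}(A)}\Big).
\end{align*}
By \eqref{dense}, the right side tends to zero if we let first $t\to0$ and then $\tau\to0$.

\textit{Step 3: Comparison.} The estimates above show that $J[v_j,B]$ is bounded. By \eqref{null} and almost minimality,
\[
E_{p_j}(u_j,B_r)\le E_{p_j}(u_j,B)\le E_{p_j}(v_j,B)+\delta_jJ[v_j,B]=E_{p_j}(v_j,B)+o(\eps_j^2).
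\]
Divide by $\eps_j^2$ and let $j\to\infty$, $t\to0$, $\tau\to0$, in this order. In view of \eqref{weak},
\begin{equation}\label{compare}
\int_{B_r^+}Q(D^mw)\le\liminf_{j\to\infty}\int_{B_r}Q_j(T_j)\le\limsup_{j\to\infty}\int_{B_r}Q_j(T_j)\le\int_{B_r^+}Q\big(D^m(w+\varphi+\ell(g))\big).
\end{equation}
The choice $\varphi=0$, $g=0$ shows that the convergence in \eqref{weak} is strong in $B_r$.

It also follows from \eqref{compare} that $\int\langle D^mw,D^m(\varphi+\ell(g))\rangle=0$ for all $\varphi$ and $g$. These functions approximate every test function $\Theta$ in \eqref{linear}. Indeed, after mollifying $\Theta$ in $x'$, we can choose $g$ with $\partial_n^{m-1}\Theta=-g\xi$ on $\{x_n=0\}$, and then $\Theta-\ell(g)\in W_0^{m,2}(B_{1/2}^+)$. Thus $w$ solves \eqref{linear}.
\end{proof}

As in \cite{Al}, the leading term of the limit can be absorbed by changing the one-dimensional solution.

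\begin{proposition}\label{improve}
Let $0<\alpha<1$. There are $\theta\in(0,\frac1{16})$ and $\eps_1>0$, depending also on $\alpha$, and a constant $C_1$ with the following property. If $\eps\le\eps_1$ and $u\in\mathscr B_p(\eps,\eps_1\eps^2)$, then there is $p'\in\mathscr H$ such that
\[
|p'-p|\le C_1\eps,\qquad u_\theta\in\mathscr B_{p'}(\theta^\alpha\eps,\eps_1\eps^2).
\]
\end{proposition}

\begin{proof}
The constants $\theta$ and $C_1$ will be fixed below, independently of any sequence. Suppose that the statement fails for $\eps_1=1/j$, $j\to\infty$. After a rotation we obtain a sequence to which Lemma \ref{strong} applies. Let $A:=D^mw(0)$ and $P:=\lim P_j$. By Lemma \ref{app},
\[
|A|\le C,\qquad|D^mw(x)-A|\le C|x|\ \text{ in }B_{1/4}^+,\qquad\langle A,P\rangle=0 .
\]
Since $w\in\mathscr X_{\R\xi}$, the components of $A$ with two or more tangential indices vanish, and those with exactly one are parallel to $\xi$. Hence there are $\eta\in\R^N$ and $b\perp e_n$, with $|\eta|+|b|\le C$, such that
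\[
A=\frac{d}{ds}\Big|_{s=0}(\xi+s\eta)\otimes(e_n+sb)^{\otimes m}.
\]
Put $e_j':=(e_n+\eps_jb)/|e_n+\eps_jb|$. The tensor $(\xi_j+\eps_j\eta)\otimes(e_j')^{\otimes m}$ equals $P_j+\eps_jA+o(\eps_j)$. Because $\langle A,P\rangle=0$, the value of $Q_j$ on it is $1+o(\eps_j)$. Multiplying $\xi_j+\eps_j\eta$ by a factor $1+o(\eps_j)$, we obtain an element $p_j'=(\xi_j',e_j')$ of $\mathscr H$ with
\[
|p_j'-p_j|\le C_1\eps_j,\qquad\eps_j^{-1}(P_{p_j'}-P_j)\to A .
\]
By the strong convergence of $T_j$,
\[
\lim_{j\to\infty}\eps_j^{-2}E_{p_j'}\big((u_j)_\theta,B_4\big)=\theta^{-n}\int_{B_{4\theta}^+}Q(D^mw-A)\le C_2\theta^2 .
\]
Fix $\theta$ with $C_2\theta^2\le\theta^{2\alpha}/2$. Then $(u_j)_\theta$ satisfies the second condition of Definition \ref{class} for large $j$. The third condition follows from Lemma \ref{close}, and the first is invariant under scaling. This is a contradiction.
\end{proof}

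\subsection{$C^{1,\alpha}$-regularity of the free boundary}

\begin{theorem}\label{main}
For every $0<\alpha<1$ there is $\eps_0=\eps_0(n,m,N,\Lambda,\alpha)>0$ with the following property. Let $u$ be a $(\kappa,\alpha)$-minimiser of \eqref{J} in $B_1$, and assume that
\[
\kappa\le\eps_0,\qquad\|u-h_p\|_{L^2(B_1)}\le\eps_0
\]
for some $p=(\xi,e_n)\in\mathscr H$. Then there is a function $g$ with $\|g\|_{C^{1,\alpha}(\{|x'|<1/2\})}\le1$ such that
\[
\Omega_u\cap\C_{1/2}=\{x\in\C_{1/2}:\ x_n>g(x')\}.
\]
\end{theorem}

\begin{proof}
Constants in this proof depend also on $\alpha$. Let $r_0:=1/32$, and let $\eps\le\min(\eps_1,r_0/2)$ be small. By Lemma \ref{compact} we can choose $\eps_0\le\eps_1\eps^2$ so small that
\begin{equation}\label{start}
B_{7/8}\cap\{x_n>\eps\}\subset B_{7/8}\cap\Omega_u\subset\{x_n\ge-\eps\},
\end{equation}
and $u_{r_0,x}\in\mathscr B_p(\eps,\eps_1\eps^2)$ for every $x\in\Gamma_u\cap B_{3/4}$.

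Fix such a point $x$. The function $u_{r_0\theta^k,x}$ is an $\eps_1(\theta^{k\alpha}\eps)^2$-minimiser in $B_4$. Hence Proposition \ref{improve} can be iterated. It gives $p_k\in\mathscr H$, with $p_0=p$, such that
\[
u_{r_0\theta^k,x}\in\mathscr B_{p_k}\big(\theta^{k\alpha}\eps,\eps_1\theta^{2k\alpha}\eps^2\big),\qquad|p_{k+1}-p_k|\le C_1\theta^{k\alpha}\eps .
\]
So $p_k$ converges to a pair $p(x)=(\xi(x),e(x))$ with $|p(x)-p_k|\le C\theta^{k\alpha}\eps$, and
\begin{equation}\label{decay}
E_{p(x)}(u,B_r(x))\le C\eps^2r^{n+2\alpha}\quad\text{for }0<r\le4r_0 .
\end{equation}

Apply Lemma \ref{close} at each of these scales. We find that $|\Omega_u\cap B_r(x)|\ge cr^n$ for $r\le r_0$. We also find a modulus of continuity $\omega$ such that
\begin{equation}\label{cone}
|(y-x)\cdot e(x)|\le\omega\big(\eps|y-x|^\alpha\big)\,|y-x|
\end{equation}
whenever $x,y\in\Gamma_u\cap B_{3/4}$ and $|x-y|\le r_0$. For such points, use \eqref{decay} in $B_r(x)$ and in $B_{2r}(y)$ with $r=|x-y|$. This gives $|P_{p(x)}-P_{p(y)}|\le C\eps r^\alpha$. Both pairs are within $C\eps$ of $p$, and therefore
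\begin{equation}\label{holder}
|e(x)-e(y)|\le C\eps|x-y|^\alpha .
\end{equation}

By \eqref{start}, each vertical segment of $\C_{1/2}$ meets $\Gamma_u$, and does so only in $\{|x_n|\le\eps\}$. By \eqref{cone} and $|e(x)-e_n|\le C\eps$, it meets $\Gamma_u$ exactly once. So $\Gamma_u\cap\C_{1/2}$ is the graph of a function $g$, with $\Omega_u$ above it and $u=0$ below it. By \eqref{cone}, the graph is differentiable at each point $x$ and has normal $e(x)$. Now \eqref{holder} gives $\|g\|_{C^{1,\alpha}}\le C\eps\le1$.
\end{proof}

We call $x_0\in\Gamma_u$ a \emph{regular point} if, near $x_0$ and in suitable coordinates, $\Omega_u$ is the region above a $C^{1,\alpha}$ graph. To find such points we use blow-ups.

\begin{lemma}\label{blow}
Let $u$ be a $(\kappa,\alpha)$-minimiser and $x_0\in\Gamma_u$. Assume that $r_j\to0$, and that the characteristic functions of the sets $\{u_{r_j,x_0}\ne0\}$ tend to zero in $L^1_{loc}(\{x_n<0\})$. Then a subsequence of $u_{r_j,x_0}$ converges, as in Lemma \ref{compact}, to a minimiser $u_0$ in $\R^n$. For some $L<\infty$ and all $R>0$,
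\begin{equation}\label{global}
u_0=0\ \text{ in }\{x_n<0\},\qquad\fint_{B_R}|D^mu_0|^2\le L,\qquad\int_{B_R}|u_0|^2\ge c_0R^{n+2m}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $R$. For large $j$, the function $u_{r_j,x_0}$ vanishes on a quarter of $B_R$. By the $BMO$ bound of Lemma \ref{cont}, the mean value of $|D^mu_{r_j,x_0}|^2$ over $B_R$ is then at most a constant $L$ that is independent of $R$. The Poincar\'e inequality and Lemma \ref{compact} give the convergence. The lower bound in \eqref{global} follows from Lemma \ref{nondeg}.
\end{proof}

\begin{corollary}\label{reduced}
Let $u$ be a $(\kappa,\alpha)$-minimiser, and let $H$ be a half-space with $x_0\in\partial H\cap\OO$. If
\[
\liminf_{r\to0}r^{-n}|(\Omega_u\,\triangle\,H)\cap B_r(x_0)|=0,
\]
then $x_0$ is a regular point. In particular, the points where $\Omega_u$ has a measure theoretic normal form a $C^{1,\alpha}$ hypersurface that is relatively open in $\Gamma_u$.
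\end{corollary}

\begin{proof}
Clearly $x_0\in\Gamma_u$, and we may assume that $H=x_0+\{x_n>0\}$. Take radii realising the lower limit, and divide them by a sequence that tends to infinity slowly. Along the resulting radii $r_j$, the rescalings of $\Omega_u$ converge to $\{x_n>0\}$ locally in measure. By Lemmas \ref{blow} and \ref{liouville}, a subsequence of $u_{r_j,x_0}$ converges to some $h_p$. Theorem \ref{main} applies to $u_{r_j,x_0}$ for large $j$.
\end{proof}

\section{Higher regularity and optimal plates}

We first transfer the regularity of the free boundary to the solution. Then we specialise to the biharmonic operator.

\subsection{$C^{m,\alpha}$-regularity of the solution}

\begin{theorem}\label{solution}
Under the assumptions of Theorem \ref{main}, the restriction of $u$ to $\Omega_u\cap\C_{1/4}$ is $C^{m,\alpha}$ up to the boundary. Moreover $D^mu(x)=P_{p(x)}$, and so $Q(D^mu(x))=1$, at every $x\in\Gamma_u\cap\C_{1/4}$.
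\end{theorem}

\begin{proof}
Let $x\in\Omega_u\cap\C_{1/4}$ and $d:=\min(\operatorname{dist}(x,\Gamma_u),r_0)$. Define $\phi$ and $\psi$ at $x$ as in Lemma \ref{cont}. We claim that
\[
\phi(d)\le C,\qquad\psi(d)\le Cd^\alpha .
\]
If $d=r_0$, this follows from Lemma \ref{nondeg}. If $d<r_0$, apply \eqref{decay} at a nearest free boundary point. It shows that for $d\le r\le r_0$ the mean square oscillation of $D^mu$ on $B_r(x)\cap\Omega_u$ is at most $Cr^{2\alpha}$, and the claim follows.

For $r\le d$ the ball $B_r(x)$ lies in $\Omega_u$. So for a small fixed $\theta$, \eqref{camp} and the triangle inequality give
\[
\psi(\theta r)\le\tfrac12\theta^\alpha\psi(r)+Cr^\alpha(1+\phi(r)),\qquad\phi(\theta r)\le\phi(r)+C\psi(r).
\]
Let $r_k:=\theta^kd$ and $M_k:=1+\max_{i\le k}\phi(r_i)$. The first inequality yields $\psi(r_k)\le CM_kr_k^\alpha$. The second then yields $M_{k+1}\le(1+Cr_k^\alpha)M_k$. Hence $M_k$ is bounded, and $\psi(r)\le Cr^\alpha$ for $r\le d$.

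Campanato's criterion in the Lipschitz domain $\Omega_u\cap\C_{1/4}$ now shows that $D^mu\in C^\alpha$. Its boundary values are determined by \eqref{decay}.
\end{proof}

\subsection{Density of regular points in the biharmonic problem}

For the rest of this section $m=2$, $N=1$ and $Q(D^2u)=|D^2u|^2$. In comparisons we may replace $|D^2u|^2$ by $(\Delta u)^2$.

The next proof uses the $n$-dimensional form of the identity behind the planar monotonicity formula of \cite{DKV,LN}. For $n\ge3$ the identity has a term of the wrong sign, but this term can be absorbed when $\Omega_u$ lies in a half-space. The eigenvalue argument in Step 2 is in the spirit of \cite{Pa}, and related computations appear in \cite{MM}.

\begin{proposition}\label{half}
Let $u_0$ be a minimiser in $\R^n$ satisfying \eqref{global}. Then $(u_0)_{s_j}\to\pm\frac12(x_n)_+^2$ locally uniformly, for some sequence $s_j\to0$.
\end{proposition}

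\begin{proof}
Let $S$ be the unit sphere, with gradient $\nabla_S$ and Laplacian $\Delta_S$. Write $x=e^t\vartheta$ with $\vartheta\in S$, and $u_0(x)=e^{2t}U(t,\vartheta)$. By \eqref{global} and the Poincar\'e inequality, the norms of $U$ in $W^{2,2}((t,t+1)\times S)$ are bounded uniformly in $t$. In these variables $\Delta^2u_0=e^{-2t}\mathcal PU$, where
\begin{align*}
\mathcal P&=\big(\partial_t^2+(n-2)\partial_t+\Delta_S\big)\big(\partial_t^2+(n+2)\partial_t+2n+\Delta_S\big)\\
&=\partial_t^4+2n\partial_t^3+(2\Delta_S+n^2+2n-4)\partial_t^2+2n(\Delta_S+n-2)\partial_t+\Delta_S(\Delta_S+2n).
\end{align*}

\textit{Step 1: Blow-ups are homogeneous.} For $\eta\in C_0^\infty(\R)$ and small $s$, replace $U$ by $U(t+se^{-nt}\eta(t),\vartheta)$. A change of variables shows that the energy depends smoothly on $s$. The derivative of the volume at $s=0$ is $-\int\eta'\chi_{\{U\ne0\}}$. The derivative of $\int(\Delta u_0)^2$ is a quadratic form in $U$, continuous in $W^{2,2}_{loc}$, which for smooth $U$ equals $2\int\eta\,U_t\,\mathcal PU$.

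We integrate this expression by parts. The terms of $\mathcal P$ of even order in $\partial_t$ give only integrals containing $\eta'$ or $\eta''$, in which $U$ is differentiated at most twice. The terms of odd order give one more such integral, together with
\[
-4n\int\eta\big(U_{tt}^2+|\nabla_SU_t|^2-(n-2)U_t^2\big).
\]
By density the resulting formula holds for $U\in W^{2,2}_{loc}$. The total derivative vanishes, and hence
\[
\int\eta\big(U_{tt}^2+|\nabla_SU_t|^2-(n-2)U_t^2\big)\le C\int(|\eta'|+|\eta''|)\big(1+|U|^2+|DU|^2+|D^2U|^2\big).
\]
For a.e.\ $t$ we have $U_t(t,\cdot)\in W_0^{1,2}(S^+)$, and the first Dirichlet eigenvalue of $S^+$ is $n-1$. So for $\eta\ge0$ the left side is at least $\int\eta\,U_t^2$. Take $\eta=1$ on $(-T,T)$, with transition intervals of unit length, and let $T\to\infty$. We conclude that
\[
\int_{\R\times S}U_t^2<\infty .
\]
By Lemma \ref{compact}, a sequence $(u_0)_{s_j}$ with $s_j\to0$ therefore converges to a homogeneous minimiser $u_1=e^{2t}V(\vartheta)$. The limit satisfies \eqref{global}. In particular $V\in W_0^{2,2}(S^+)$ and $V\not\equiv0$.

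\textit{Step 2: Classification.} Let
\[
\mathcal Q(V,W):=\int_{S^+}\big(\Delta_SV\,\Delta_SW-2n\nabla_SV\cdot\nabla_SW\big).
\]
Multiplying $u_1$ by $1+se^{-nt}\eta(t)$ does not change $\Omega_{u_1}$ for small $s$. The first variation gives $\mathcal Q(V,V)\int\eta\,dt=0$, so $\mathcal Q(V,V)=0$.

The function $V_0:=\vartheta_n^2$ belongs to $W_0^{2,2}(S^+)$ and satisfies $(\Delta_S+2n)V_0=2$. Therefore $\mathcal Q(V_0,W)=2\int_{S^+}\Delta_SW=0$ for all $W\in W_0^{2,2}(S^+)$. Choose $a\in\R$ so that $W:=V-aV_0$ is orthogonal to $\vartheta_n$ in $L^2(S^+)$. Then $\mathcal Q(W,W)=0$.

Expand $W$ in orthonormal Dirichlet eigenfunctions of $S^+$, with eigenvalues $\lambda_i$ and coefficients $a_i$. Then
\[
0=\mathcal Q(W,W)=\sum_i\lambda_i(\lambda_i-2n)a_i^2 .
\]
The first eigenfunction is a multiple of $\vartheta_n$, and it does not occur in the sum. The next eigenvalue is $2n$, with eigenfunctions $\vartheta_n\vartheta_i$, $i<n$. Hence $W=\vartheta_n(b\cdot\vartheta')$ for some $b\in\R^{n-1}$. The normal derivative of $W$ vanishes on the equator, so $b=0$. Thus $u_1=a(x_n)_+^2$ with $a\ne0$, and Lemma \ref{liouville} gives $|a|=1/2$.
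\end{proof}

\begin{theorem}\label{plate}
Let $n\ge2$, and let $u$ be a $(\kappa,\alpha)$-minimiser in $\OO$ for $Q=|D^2u|^2$. A point $x_0\in\Gamma_u$ is regular if and only if
\begin{equation}\label{criterion}
\liminf_{r\to0}\ \min_{|e|=1}\ r^{-n}\big|\Omega_u\cap B_r(x_0)\cap\{(x-x_0)\cdot e<0\}\big|=0 .
\end{equation}
The regular points form a dense, relatively open subset of $\partial\overline{\Omega_u}\cap\OO$. Suppose in addition that
\begin{equation}\label{pde}
\Delta^2u+\lambda_*\Delta u=0\quad\text{in }\Omega_u
\end{equation}
for a constant $\lambda_*$. (Minimisers of \eqref{bih} satisfy this with $\lambda_*=0$.) Then the regular points form a $C^\infty$ hypersurface.
\end{theorem}

\begin{proof}
Regular points clearly satisfy \eqref{criterion}. Conversely, assume \eqref{criterion}. Rotate so that the minimising directions converge to $e_n$ along a subsequence, and pass to smaller radii $r_j$ as in Corollary \ref{reduced}. Then Lemma \ref{blow} applies and gives a limit $u_0$. By Proposition \ref{half}, $(u_0)_s$ is within $\eps_0/2$ of $\pm\frac12(x_n)_+^2$ in $L^2(B_1)$ for some $s>0$. Hence $u_{sr_j,x_0}$ satisfies the assumptions of Theorem \ref{main} for large $j$, and $x_0$ is regular.

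Let $x\in\partial\overline{\Omega_u}\cap\OO$, and choose $z\notin\overline{\Omega_u}$ close to $x$. Let $x_0$ be a point of $\overline{\Omega_u}$ nearest to $z$. Then $|x_0-x|\le2|z-x|$, and $x_0$ lies on the boundary of a ball in which $u=0$. So $x_0$ satisfies \eqref{criterion}. This proves the density.

Finally assume \eqref{pde}, and work near a regular point. By the first paragraph, Theorem \ref{solution} applies after rescaling. Thus $u$ is $C^{2,\alpha}$ up to $\Gamma_u$, and $D^2u=\pm e(x)\otimes e(x)$ on $\Gamma_u$, with a locally constant sign. The function $v:=\Delta u+\lambda_*u$ is harmonic in $\Omega_u$ and equals the constant $\pm1$ on $\Gamma_u$.

We use the following theorem of Kinderlehrer and Nirenberg \cite{KN}. Let $\Gamma$ be a $C^1$ hypersurface, and let $u$ be $C^2$ up to $\Gamma$ from one side, with $u=|\nabla u|=0$ on $\Gamma$. If $\Delta u$ is the restriction of a nonvanishing function that is $C^{k,\alpha}$ near $\Gamma$, $k\ge1$, then $\Gamma$ is $C^{k+1,\alpha}$.

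Suppose that $\Gamma_u$ is $C^{k,\alpha}$ for some $k\ge1$. The Schauder estimates show that $v$, and then $u$, are $C^{k,\alpha}$ up to $\Gamma_u$. Hence $\Delta u=v-\lambda_*u$ has a $C^{k,\alpha}$ extension across $\Gamma_u$, and $\Gamma_u$ is $C^{k+1,\alpha}$. The theorem follows by induction.
\end{proof}

\subsection{Plates of least buckling load}

In terms of the eigenfunction, the problem of P\'olya and Szeg\H{o} is to minimise
\begin{equation}\label{ps}
|\Omega_u|^{2/n}\,\frac{\int_{\R^n}(\Delta u)^2}{\int_{\R^n}|\nabla u|^2}
\qquad\text{over }u\in W^{2,2}(\R^n)\text{ with }0<|\Omega_u|<\infty .
\end{equation}

\begin{corollary}\label{buckling}
Let $n\ge2$, and let $u$ be a minimiser of \eqref{ps}. Then $\Omega_u$ is bounded and open, and a dense, relatively open subset of $\partial\overline{\Omega_u}$ is a $C^\infty$ hypersurface. This subset contains every point of $\Gamma_u$ that satisfies \eqref{criterion}. In particular it contains all points with a measure theoretic normal or an exterior ball.
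\end{corollary}

\begin{proof}
Write $a(v):=\int|D^2v|^2=\int(\Delta v)^2$ and $b(v):=\int|\nabla v|^2$. Multiply $u$ by a constant so that $a(u)=\frac n2|\Omega_u|$. Constants in this proof depend on $u$.

Let $B$ be a ball of radius $r$, and let $v\in u+W_0^{2,2}(B)$ satisfy $J[v,B]\le J[u,B]$. By the Poincar\'e inequality for $v-u$,
\[
|b(v)-b(u)|=\Big|\int_B(v-u)\Delta(u+v)\Big|\le Cr^2J[u,B].
\]
This is at most $b(u)/2$ if $r\le r_*$, where $r_*$ does not depend on the centre of $B$. By minimality and the inequality $\log s\le s-1$,
\[
\log\frac{b(v)}{b(u)}\le\log\frac{a(v)}{a(u)}+\frac2n\log\frac{|\Omega_v|}{|\Omega_u|}\le\frac{J[v,B]-J[u,B]}{a(u)} .
\]
Thus $J[u,B]\le J[v,B]+Cr^2J[u,B]$. After decreasing $r_*$, we see that $u$ is a $(\kappa,\frac12)$-minimiser, and a $1$-minimiser, in every ball of radius $r_*$.

By Lemma \ref{cont}, $\Omega_u$ is open. Since $u\in L^2(\R^n)$, Lemma \ref{nondeg} shows that $u$ vanishes outside a large ball. Variations supported in $\Omega_u$ give \eqref{pde} with $\lambda_*=a(u)/b(u)$. It remains to apply Theorem \ref{plate}.
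\end{proof}

\appendix

\section{Estimates for the linearised problem}

The following lemma belongs to the classical theory of elliptic boundary value problems. We give the argument because the boundary conditions in \eqref{linear} are of mixed type.

\begin{lemma}\label{app}
Let $w$ solve \eqref{linear} in $B_r^+$. Then $w$ is smooth in $\overline{B^+_{r/2}}$, and
\[
\|w\|_{C^{m+1}(B_{r/2}^+)}\le C_r\|w\|_{W^{m,2}(B_r^+)} .
\]
Moreover, $\langle D^mw,\eta\otimes e_n^{\otimes m}\rangle=0$ on $B_{r/2}\cap\{x_n=0\}$ for every $\eta\in Y$.
\end{lemma}

\begin{proof}
The space $\mathscr X_Y$ is preserved by tangential translations and by multiplication with smooth scalar functions. Hence a tangential difference quotient $w^s$ also solves \eqref{linear}, in a smaller half-ball. Testing with $\zeta^{2m}w^s$, where $\zeta$ is a cut-off function, gives
\[
\int\zeta^{2m}|D^mw^s|^2\le C_\zeta\|w^s\|^2_{W^{m-1,2}(\operatorname{supp}\zeta\cap B_r^+)}\le C_\zeta\|w\|^2_{W^{m,2}(B_r^+)} .
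\]
By iteration, all tangential derivatives of $w$ belong to $W^{m,2}$ locally up to $\{x_n=0\}$, with corresponding estimates.

In $B_r^+$ the function $w$ is a smooth solution of an elliptic system of order $2m$. Up to sign, the coefficient of $\partial_n^{2m}w$ is the matrix of the positive definite form $\eta\mapsto Q(\eta\otimes e_n^{\otimes m})$. So $\partial_n^{2m}w$ is a combination of derivatives of order $2m$ that contain at most $2m-1$ normal differentiations. Suppose that $\partial_n^iw$ and all its tangential derivatives are in $L^2$ for $i\le k$, where $k\ge m$. If $k<2m-1$, integrate this relation $2m-k-1$ times in $x_n$, starting from an interior hyperplane. Otherwise differentiate it $k+1-2m$ times in $x_n$. In both cases we obtain the same property for $k+1$. The estimate now follows from the Sobolev embedding theorem.

Finally, test \eqref{linear} with $\varphi=\zeta x_n^{m-1}\eta/(m-1)!$, where $\zeta\in C_0^\infty(B_{r/2})$, and integrate by parts. The only term that remains is $-\int_{\{x_n=0\}}\zeta\,\langle D^mw,\eta\otimes e_n^{\otimes m}\rangle$. Since $\zeta$ is arbitrary, the last statement follows.
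\end{proof}

\addcontentsline{toc}{section}{\numberline{}References}
\end{document}
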